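\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Rogue waves of the focusing NLS equation]{Classification and nondegeneracy of the rogue waves of the focusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all smooth solutions of the focusing cubic Schr\"odinger equation on a unit background which have finite space-time energy. By means of B\"acklund transformations, each of them is shown to be a rational rogue wave and to be nondegenerate. It follows that the energy is quantized, and that up to symmetries the Peregrine solution is the only nontrivial solution of least energy.
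\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The focusing nonlinear Schr\"odinger equation governs the modulation of wave trains in deep water and in optical fibres. With the amplitude of the background normalized to one, it reads
\begin{equation}\label{NLS}
i\partial_tq+\tfrac12\partial_x^2q+(|q|^2-1)q=0,\qquad (x,t)\in\R^2 .
\end{equation}
The constants of modulus one represent the plane wave. The equation was integrated by Zakharov and Shabat \cite{ZS}. In 1983 Peregrine \cite{P} found the solution
\[
P(x,t)=1-\frac{4(1+2it)}{1+4x^2+4t^2},
\]
which returns to the plane wave in every direction of space-time. It has become the standard model of a rogue wave \cite{AAT,SG}, and it has been observed in fibres and in water tanks \cite{Ki,CHA}.

The function $P$ is the first member of a hierarchy of rational solutions with the same property. These have been constructed by several methods \cite{EKK,AAS,GLL,OY,DM}. The rogue waves of order $n$ depend on $n$ complex parameters. We denote them by $q_{n,c}$, $c\in\C^n$, and recall their construction in Section \ref{family}. In our normalization $q_0=1$, and the $q_{1,c}$ are the translates of $-P$. Bilman and Miller \cite{BM} built an inverse scattering transform which accommodates these solutions. For the instability of $P$ we refer to \cite{Mu,CSS,AFM}.

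These works construct and study particular solutions. They leave open whether \eqref{NLS} has any \emph{other} waves localized in both space and time, and we know of no earlier classification. We measure localization by the space-time energy
\[
E(q)=\int_\R e(t)\,dt,\qquad e(t)=\int_\R\Big(|\partial_xq|^2+(|q|^2-1)^2\Big)dx .
\]
It vanishes only for the plane waves, and it is infinite for nontrivial breathers periodic in $x$ or in $t$. The question has the following answer.

\begin{theorem}\label{main}
Let $q$ be a smooth solution of \eqref{NLS} with $E(q)<+\infty$. Then
\[
q=e^{i\theta}q_{n,c}
\]
for unique $n\geq0$, $c\in\C^n$ and $\theta\in\R/2\pi\mathbb{Z}$. Conversely, each of these functions is a smooth rational solution of finite energy.
\end{theorem}

We do not assume that $q$ is bounded, that it has a limit at infinity, or that it decays at any rate. The closest result known to us concerns another equation. Liu, Wei and Yang \cite{LWY} proved that the algebraically decaying travelling waves of the KP-I equation are rational. Their equation is of elliptic type, whereas \eqref{NLS} is not. Its linearization at $q=1$ has both exponentially growing and propagating modes.

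Theorem \ref{main} implies a quantization of the energy, which recalls that of Brezis, Merle and Rivi\`ere \cite{BMR} for the Ginzburg--Landau equation.

\begin{theorem}\label{quant}
Let $q$ and $n$ be as in Theorem \ref{main}. Then
\[
\int_{\R^2}|\partial_xq|^2=\int_{\R^2}(|q|^2-1)^2=4\pi n(n+1),\qquad
\sup_{\R^2}|q|^2\leq1+\frac{E(q)}{2\pi},
\]
and equality holds in the last estimate for $q_{n,0}$. If $0<E(q)<48\pi$, then $q=e^{i\theta}P(x-x_0,t-t_0)$ for some $\theta,x_0,t_0\in\R$.
\end{theorem}

For the explicit rogue waves, the value of the second integral was found by Ankiewicz and Akhmediev \cite{AA}, and the height $2n+1$ is known \cite{AAS,WYWH}. What is new is that these statements cover every solution of finite energy.

The last theorem is the infinitesimal form of the classification. Throughout, $z=x+it$ and $r=|z|$.

\begin{theorem}\label{nondeg}
Let $q=q_{n,c}$, and let $\phi$ be a smooth solution of
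\begin{equation}\label{lin}
i\partial_t\phi+\tfrac12\partial_x^2\phi+(|q|^2-1)\phi+2\re(\bar q\phi)\,q=0
\end{equation}
such that
\begin{equation}\label{class}
\partial_x\phi,\quad \re(\bar q\phi),\quad (1+r)^{-3/2}\phi\ \in L^2(\R^2).
\end{equation}
Then $\phi$ is a real linear combination of $iq$ and the derivatives of $q_{n,c}$ with respect to $\re c_j$, $\im c_j$. These $2n+1$ functions satisfy \eqref{lin}, \eqref{class} and are linearly independent.
\end{theorem}

The first two conditions in \eqref{class} say that the linearized energy is finite. The third holds for every bounded function.

The strategy comes from Liu and Wei \cite{LW}. They join the KP-I lump to the trivial solution by B\"acklund transformations, and carry the kernel of the linearized operator down this chain to an equation with constant coefficients. Theorem \ref{nondeg} is proved in this way. For Theorem \ref{main} we run the descent on the nonlinear equation, starting from an unknown solution. The difficulty is to show that a descent exists and stops.

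To this end we use a combination of the two Lax operators, $\partial_t-\lambda\partial_x-W$, in which $|W|^2$ is a multiple of the energy density. For nonreal $\lambda$ this is a Cauchy--Riemann operator with an $L^2$ potential. Operators of this form are familiar from Ward's chiral model \cite{Vi,DTU}. Fredholm theory then gives a parallel matrix field $S$ which is meromorphic in $\lambda$, even at the branch points $\pm i$ of the continuous spectrum. Finiteness of the energy provides times of order $1/\im\lambda$ at which $q$ is very close to the plane wave, and this allows us to continue $S$ across the real axis. Thus $S$ is rational, and a suitable B\"acklund transformation lowers the order of its poles. This last step and the computation of the energy are modelled on the work of Uhlenbeck \cite{U} and Valli \cite{V} on harmonic two-spheres.

Section \ref{Sec2} contains the Lax pair, the B\"acklund transformation and the construction of $q_{n,c}$. Theorems \ref{main} and \ref{quant} are proved in Section \ref{Sec3}, and Theorem \ref{nondeg} in Section \ref{Sec4}.

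\section{Preliminaries}\label{Sec2}

Let $\sigma_3=\operatorname{diag}(1,-1)$ and
\[
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\qquad
W=\frac i2\begin{pmatrix}|q|^2-1&\partial_xq\\ \partial_x\bar q&1-|q|^2\end{pmatrix}.
\]
Both matrices are traceless and skew-Hermitian, and $4\det W$ is the energy density. For $\lambda\in\C$ set
\[
U=-i\lambda\sigma_3+Q,\qquad V=\lambda U+W,\qquad A=U\,dx+V\,dt .
\]
Then $A(\bar\lambda)^*=-A(\lambda)$ and $\det U=\lambda^2+|q|^2$. Equation \eqref{NLS} is equivalent to the flatness of $d-A$, that is, to
\begin{equation}\label{flat}
(\partial_t-\lambda\partial_x)U-[W,U]=\partial_xW .
\end{equation}
A vector $\psi$ is called \emph{parallel} at $\lambda$ if $d\psi=A(\lambda)\psi$. A traceless matrix $M$ is called parallel at $\lambda$ if $dM=[A(\lambda),M]$. We write $\Psi(x,t,\lambda)$ for the solution of $d\Psi=A\Psi$ with $\Psi(0,0,\lambda)=I$. It is entire in $\lambda$.

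Matrices carry the operator norm. For $\psi=(\psi^1,\psi^2)^T$ we put $\psi^\perp=(-\overline{\psi^2},\overline{\psi^1})^T$, so that $\det(\psi,\psi^\perp)=|\psi|^2$.

\subsection{The B\"acklund transformation}

The following transformation is classical \cite{MS}. We give the proof because it will be linearized later.

\begin{lemma}\label{back}
Let $q$ solve \eqref{NLS} and let $\psi\neq0$ be parallel at $\lambda=i$. Let $\Pi$ be the orthogonal projection onto $\psi$, $\Pi^\perp=I-\Pi$, and
\[
G=\frac{\lambda-i}{\lambda+i}\,\Pi+\Pi^\perp .
\]
Then $\tilde q=\mathcal B(q,\psi):=q+4\Pi_{12}$ solves \eqref{NLS}, and its Lax matrices satisfy
\begin{equation}\label{gauge}
\tilde A=GAG^{-1}+dG\,G^{-1},\qquad \tilde W=W+2i\partial_x\Pi .
\end{equation}
The vector $\tilde\psi=\psi^\perp/|\psi|^2$ is parallel for $\tilde q$ at $\lambda=i$, and $\mathcal B(\tilde q,\tilde\psi)=q$. With $\nu=\psi/|\psi|$,
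\begin{equation}\label{jac}
4(\det\tilde W-\det W)\,dx\wedge dt=8\,d\im(\nu^*d\nu).
\end{equation}
\end{lemma}

\begin{proof}
Define $\tilde A=\tilde U\,dx+\tilde V\,dt$ by the first formula in \eqref{gauge}. It is flat, and it has at most simple poles at $\pm i$. Its residue at $i$ is $2i(\Pi^\perp A(i)-d\Pi)\Pi$, which vanishes because $\psi$ is parallel. Since $G(\bar\lambda)^*=G(\lambda)^{-1}$, the residue at $-i$ vanishes too. Letting $\lambda\to\infty$ we find
\[
\tilde U=U+2[\sigma_3,\Pi],\qquad \tilde V-\lambda\tilde U=W+2i\partial_x\Pi .
\]
The equation $\partial_x\psi=(\sigma_3+Q)\psi$ gives
\[
4\partial_x\Pi_{11}=8\re(\bar q\,\Pi_{12})+16|\Pi_{12}|^2=|\tilde q|^2-|q|^2 .
\]
Hence $\tilde A$ is the Lax connection of $\tilde q$, and $\tilde q$ solves \eqref{NLS}.

The matrix $G(i)=\Pi^\perp$ sends parallel vectors of $q$ to parallel vectors of $\tilde q$. It sends a parallel $\chi$ with $\det(\psi,\chi)=1$ to $\tilde\psi$. The projection onto $\tilde\psi$ is $\Pi^\perp$, so $\mathcal B(\tilde q,\tilde\psi)=q$.

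Finally, let $a=\Pi^\perp\partial_x\nu$ and $b=\Pi^\perp\partial_t\nu$. From $(\partial_t-i\partial_x)\psi=W\psi$ and \eqref{gauge},
\[
\Pi^\perp W\nu=b-ia,\qquad \Pi^\perp\tilde W\nu=b+ia,\qquad \nu^*\tilde W\nu=\nu^*W\nu .
\]
Therefore $\det\tilde W-\det W=|b+ia|^2-|b-ia|^2=4\im(\partial_x\nu^*\partial_t\nu)$, which is \eqref{jac}.
\end{proof}

\subsection{The rogue waves}\label{family}

Let $\chi\ne0$ be parallel at $\lambda=i$. Every other line of parallel vectors contains exactly one vector of the form
\begin{equation}\label{second}
\psi=F\chi+\frac{\chi^\perp}{|\chi|^2}.
\end{equation}
We have $d\chi^\perp=-A^*\chi^\perp$, and $A+A^*=2\sigma_3\,dx+2iQ\,dt$ at $\lambda=i$. So the $\chi$-component of $d\psi=A\psi$ reads
\begin{equation}\label{dF}
dF=\frac{\chi^*(2\sigma_3\,dx+2iQ\,dt)\chi^\perp}{|\chi|^4}.
\end{equation}
These lines are thus parametrized by $F(0,0)\in\C$.

Start from $q_0=1$ and $\chi_0=(1,-1)^T$. Given $q_n$ and $\chi_n$, let $\psi_{n+1}$ be the vector \eqref{second} with $F(0,0)=c_{n+1}$, and set
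\[
q_{n+1}=\mathcal B(q_n,\psi_{n+1}),\qquad \chi_{n+1}=\frac{\psi_{n+1}^\perp}{|\psi_{n+1}|^2}.
\]
This defines smooth solutions $q_n=q_{n,c}$, $c=(c_1,\dots,c_n)$. At the first step $F=z+c_1$, and $q_1=-P(x+\re c_1,t+\im c_1)$.

We write $O_*(r^a)$ for a function whose derivatives of order $j$ in $(x,t)$, and of any order in $(\re c,\im c)$, are $O(r^{a-j})$ as $r\to\infty$, locally uniformly in $c$.

\begin{lemma}\label{asym}
Let $s=(-1)^n$. The function $q_n$ is rational in $(x,t)$. There are constants $\alpha_n,\beta_n\neq0$ such that
\begin{gather*}
q_n=s+O_*(r^{-1}),\qquad W_n=O_*(r^{-2}),\\
\chi_n=\alpha_nz^{-n}\big((1,-s)^T+O_*(r^{-1})\big),\qquad
\psi_{n+1}=\beta_nz^{n+1}\big((1,-s)^T+O_*(r^{-1})\big).
\end{gather*}
Moreover $E(q_n)=8\pi n(n+1)$.
\end{lemma}

\begin{proof}
Suppose the expansions of $q_n$, $W_n$, $\chi_n$ hold. Then \eqref{dF} gives
\[
dF=s\alpha_n^{-2}z^{2n}dz+O_*(r^{2n-1}),
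\]
with no error term when $n=0$. Hence $F=s\alpha_n^{-2}z^{2n+1}/(2n+1)+O_*(r^{2n})$, and the expansion of $\psi_{n+1}$ follows. The projection onto $\psi_{n+1}$ is then constant up to $O_*(r^{-1})$, and its $(1,2)$ entry tends to $-s/2$. By Lemma \ref{back} this gives the expansions of $q_{n+1}$, $W_{n+1}$, $\chi_{n+1}$.

For $\psi=\psi_{n+1}$ we have $\im(\nu^*d\nu)=(n+1)\,d\arg z+O(r^{-2})$. By \eqref{jac} and Stokes' theorem, $E(q_{n+1})-E(q_n)=16\pi(n+1)$.

For rationality, let $U_0$ be the matrix $U$ of $q_0$, and let $G_1,\dots,G_n$ be the matrices $G$ of the first $n$ steps. If these are rational in $(x,t)$, so are the Taylor coefficients at $\lambda=i$ of
\[
\Phi=G_n\cdots G_1\exp\big((x+\lambda t)U_0\big).
\]
The matrix $\Psi$ of $q_n$ is $\Phi(x,t,\lambda)\Phi(0,0,\lambda)^{-1}$. Its value at $\lambda=i$ is a finite combination of these coefficients. So $\psi_{n+1}$, $G_{n+1}$ and $q_{n+1}$ are rational.
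\end{proof}

\section{Classification of the solutions of finite energy}\label{Sec3}

A \emph{Killing field} of a solution $q$ is a traceless matrix $S(x,t,\lambda)$, parallel at each $\lambda\neq\pm i$ and rational in $\lambda$ with no finite poles other than $\pm i$, such that
\begin{equation}\label{kill}
\det S=\lambda^2+1,\qquad S(\bar\lambda)^*=-S(\lambda),\qquad S=U+O(\lambda^{-1})\ \text{ as }\lambda\to\infty .
\end{equation}
Its \emph{order} is the order of the pole at $i$. Since $\Psi$ is entire, this does not depend on $(x,t)$.

\begin{proposition}\label{exist}
Every smooth solution of finite energy has a Killing field.
\end{proposition}

The proof occupies the next two subsections. In them $q$ is a fixed smooth solution of finite energy, constants may depend on $q$, and $\lambda=\xi+i\eta$. We let $k$ denote either square root of $\lambda^2+1$.

\subsection{The Killing field in the upper half plane}

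\begin{lemma}\label{bounds}
The function $q$ is bounded, and $W\in L^2\cap L^4(\R^2)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth real cutoff equal to one on $[-1,1]$, and let $m_a(t)=\int\zeta(x-a)^2|q|^2dx$. Since $\partial_t|q|^2=-\partial_x\im(\bar q\,\partial_xq)$, we have $|m_a'|\leq Cm_a^{1/2}e^{1/2}$. Also $m_a\leq C(1+e^{1/2})$, and each unit interval contains a time with $e(t)\leq E(q)$. Hence $m_a(t)\leq C$ for all $a$ and $t$. The Sobolev inequality in $x$ now gives
\begin{equation}\label{sob}
\sup_x|q(x,t)|^2\leq C\big(1+\|\partial_xq(\cdot,t)\|_{L^2}\big).
\end{equation}

The function $v=\partial_xq\in L^2(\R^2)$ solves $i\partial_tv+\frac12\partial_x^2v=f$, where by \eqref{sob}
\[
\|f(\cdot,t)\|_{L^2}\leq C\big(e(t)^{1/2}+e(t)\big).
\]
Multiply $v$ by a cutoff in time. The product lies in $L^2(\R^2)$, has compact support in $t$, and solves the same equation with a right side in $L^1_tL^2_x$. It is therefore given by Duhamel's formula. The Strichartz estimate from $L^1_tL^2_x$ to $L^\infty_tL^2_x\cap L^6_{x,t}$ yields
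\[
\sup_{j\leq t\leq j+1}\|v(\cdot,t)\|_{L^2}+\|v\|_{L^6(\R\times[j,j+1])}\leq C\Big(\int_{j-1}^{j+2}e\Big)^{1/2},\qquad j\in\mathbb Z .
\]
So $q$ is bounded by \eqref{sob}, and $v\in L^2\cap L^6(\R^2)$. The lemma follows.
\end{proof}

Since $W$ is skew-Hermitian, the Hermitian parts of $U$ and $V$ are $O(|\eta|)$ and $O(|\eta|(1+|\lambda|))$. Consequently a matrix $M$ parallel at $\lambda$ satisfies
\begin{equation}\label{trans}
|M(x,t)|\leq\exp\Big(C|\eta|\big(|x-x'|+(1+|\lambda|)|t-t'|\big)\Big)|M(x',t')| .
\end{equation}
If $D_z$ is the square of centre $z$ and side $(1+|\lambda|)^{-2}$, it follows that
\begin{equation}\label{point}
|M(z)|\leq C(1+|\lambda|)\|M\|_{L^4(D_z)} .
\end{equation}

\begin{lemma}\label{mero}
There is a meromorphic map $\lambda\mapsto Y(\lambda)$ from $\{\eta>0\}$ to $L^4(\R^2;\mathfrak{sl}_2(\C))$ such that, away from its poles, $S=U+Y$ is parallel and $\det S=\lambda^2+1$. For some $\eta_1>1$,
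\begin{equation}\label{large}
\|Y(\lambda)\|_{L^4}\leq C/\eta\qquad\text{when }\eta\geq\eta_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal D=\partial_t-\lambda\partial_x-[W,\cdot\,]$. By \eqref{flat}, $\mathcal DS=0$ is equivalent to $\mathcal DY=-\partial_xW$. We solve this equation in the form
\[
Y-K_\lambda Y=-B_\lambda W,\qquad K_\lambda Y=\frac{i}{2\pi(x+\lambda t)}*[W,Y].
\]
The convolution kernel is the fundamental solution of $\partial_t-\lambda\partial_x$, and $B_\lambda$ is the Fourier multiplier $\partial_x(\partial_t-\lambda\partial_x)^{-1}$.

In the variables $(x+\xi t,\eta t)$, the operator $\partial_t-\lambda\partial_x$ is $\eta$ times a fixed Cauchy--Riemann operator. The Calder\'on--Zygmund inequality, and the Hardy--Littlewood--Sobolev inequality from $L^{4/3}$ to $L^4$, therefore give
\[
\|B_\lambda\|_{L^4\to L^4}\leq C\eta^{-1},\qquad \|K_\lambda\|_{L^4\to L^4}\leq C\eta^{-1/2}\|W\|_{L^2}.
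\]
Both families are holomorphic in $\lambda$. The operator $K_\lambda$ is compact. For smooth compactly supported $W$ this follows from Rellich's theorem and the decay of the kernel, and the general case follows by approximation in $L^2$.

For large $\eta$ we have $\|K_\lambda\|\leq\frac12$. By the analytic Fredholm theorem, $I-K_\lambda$ is invertible outside a discrete set and its inverse is meromorphic. This defines $Y$ and proves \eqref{large}. By elliptic regularity $Y$ is smooth in $(x,t)$.

Fix $\lambda$ with $I-K_\lambda$ invertible, and put $\hat S=\Psi^{-1}S\Psi$. The equation $\mathcal DS=0$ says that $(\partial_t-\lambda\partial_x)\hat S=0$. So for $h\in\R$ the matrix
\[
Z(x,t)=\Psi(x,t)\big(\hat S(x+h,t)-\hat S(x,t)\big)\Psi(x,t)^{-1}
\]
satisfies $\mathcal DZ=0$. The matrices $T_y=\Psi(x+y,t)\Psi(x,t)^{-1}$ and their inverses are uniformly bounded for $|y|\leq|h|$, and
\[
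Z=T_h^{-1}Y(x+h,t)T_h-Y(x,t)+\int_0^hT_y^{-1}\partial_xQ(x+y,t)T_y\,dy .
\]
Hence $Z\in L^4$. Then $Z-K_\lambda Z$ is an entire function of $x+\lambda t$ lying in $L^4$, so it vanishes, and $Z=0$. Thus $\hat S$ is constant, which means that $S$ is parallel.

In particular $\det S$ is constant. Since $\det S-\lambda^2-1\in L^2+L^4$, we get $\det S=\lambda^2+1$. Both conclusions extend by continuity to every $\lambda$ which is not a pole of $Y$.
\end{proof}

The constant $\hat S(\lambda)$ is the average of $\Psi^{-1}S\Psi$ over a unit square. Hence $S=\Psi\hat S\Psi^{-1}$ is meromorphic in $\lambda$ at each point $z$. By \eqref{point},
\begin{equation}\label{supS}
\sup_z|S(z,\lambda)|\leq C(1+|\lambda|)\big(1+\|Y(\lambda)\|_{L^4}\big).
\end{equation}

\begin{lemma}\label{poles}
The only possible pole of $Y$ is $\lambda=i$.
\end{lemma}

\begin{proof}
Suppose $\lambda\neq i$ is a pole, so that $k\neq0$. The leading Laurent coefficient $M$ is nonzero, parallel at $\lambda$, and in $L^4$. It is nilpotent because $\det S$ has no pole. By \eqref{point}, $M\to0$ at infinity.

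Let $L_j$ be the line $\{t=j\}$ if $\im k\neq0$, and the line $\{x=j\}$ if $k$ is real. In both cases $\im\big(k(x+\lambda t)\big)$ is nonconstant on $L_j$. Let $z_j$ be a maximum point of $|M|$ on $L_j$, and consider the translates
\[
q(z_j+\cdot),\qquad M_j=M(z_j+\cdot)/|M(z_j)| .
\]

Since $|z_j|\to\infty$, the translates of $W$ tend to zero in $L^2_{loc}$. By \eqref{NLS}, the translates of $\partial_tq$ then tend to zero locally in $L^2_tH^{-1}_x$. By the Aubin--Lions lemma, a subsequence of $q(z_j+\cdot)$ converges in $L^2_{loc}$, and the limit is a constant of modulus one. Let $U_\infty$ be its matrix $U$.

By \eqref{trans} and Lemma \ref{bounds}, $M_j$ is bounded in $W^{1,4}_{loc}$. A subsequence converges locally uniformly to a nilpotent $M_\infty$, with $|M_\infty(0)|=1$ and $dM_\infty=[U_\infty,M_\infty](dx+\lambda\,dt)$. The eigenvalues of $[U_\infty,\cdot\,]$ are $0,\pm2ik$, so
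\[
M_\infty=aU_\infty+e^{2ik(x+\lambda t)}N_++e^{-2ik(x+\lambda t)}N_-
\]
with constant $a$, $N_\pm$. Since $|M_\infty|\leq1$ on $L_0$, we have $N_\pm=0$. Then $a^2k^2=\det M_\infty=0$. This gives $M_\infty=0$, a contradiction.
\end{proof}

\subsection{Continuation across the real axis}

Set
\[
\kappa(\lambda)=\min\Big\{1,\frac{|\xi|\eta}{1+|\lambda|}\Big\},\qquad \omega(T)=\int_T^{\infty}e(t)\,dt .
\]

\begin{lemma}\label{far}
There are $\varepsilon_0,C>0$ with the following property. Suppose $\eta>0$, $\xi\neq0$, $|\lambda-i|\geq\frac12$, $T>0$, and
\[
\sigma:=\Big(\frac{\omega(T)}{T\kappa(\lambda)}\Big)^{1/2}\leq\varepsilon_0 .
\]
Then $\sup_x|Y(x,t,\lambda)|\leq C(1+|\lambda|)\sigma$ for some $t\in[T,2T]$.
\end{lemma}

\begin{proof}
Here $|k|$ is comparable to $1+|\lambda|$. From $\re k\,\im k=\xi\eta$ we get $|\im k|\geq\kappa/C$. Choose $t\in[T,2T]$ with
\[
e(t)\leq\omega(T)/T=\kappa\sigma^2,\qquad Y(\cdot,t,\lambda)\in L^4(\R).
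\]
This is possible, since the first condition holds on a set of positive measure and the second almost everywhere.

On this line $\sup_x\big||q|^2-1\big|^2\leq Ce(t)$. So we can write $q=|q|e^{i\vartheta}$, with $\sup_x\big||q|-1\big|\leq C\sigma$. Let $R=e^{i\vartheta\sigma_3/2}$ and $S^\sharp=R^{-1}SR$, and let $U_0$ be the matrix $U$ of the solution $1$. Then
\[
\partial_xS^\sharp=[U_0+X,S^\sharp],\qquad
X=(|q|-1)\begin{pmatrix}0&1\\-1&0\end{pmatrix}-\frac i2\,\partial_x\vartheta\,\sigma_3,
\]
and $\|X\|_{L^2(\R)}\leq Ce(t)^{1/2}$.

Decompose $S^\sharp=aU_0+N$, where $N=N_++N_-$ and $[U_0,N_\pm]=\pm2ikN_\pm$. The projections onto the three components are uniformly bounded, because $|U_0|\leq C|k|$. We have
\[
\partial_xN_\pm=\pm2ikN_\pm+[X,S^\sharp]_\pm ,
\]
and $N_\pm$ is bounded by \eqref{supS}. Hence $N_\pm$ is the convolution of the last term with a one-sided exponential kernel of $L^2$ norm $|4\im k|^{-1/2}$. It follows that
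\[
\sup|N|\leq C\sigma\sup|S^\sharp| .
\]
Since $N$ anticommutes with $U_0$, we also have $k^2=\det S^\sharp=a^2k^2+\det N$. Therefore $|S^\sharp|\leq C(|k|+|N|)$. For small $\varepsilon_0$ we conclude that
\[
\sup|N|\leq C\sigma|k|,\qquad a^2=1+O(\sigma^2).
\]

By continuity, $a$ is close to $1$ on the whole line or close to $-1$ on the whole line. Now $R^{-1}YR=(a-1)U_0+N+O(\sigma)$. In the second case $|Y|$ would be bounded from below, contrary to $Y(\cdot,t,\lambda)\in L^4$. So $a=1+O(\sigma^2)$, and the estimate follows.
\end{proof}

We extend $S$ to the lower half plane by $S(\lambda)=-S(\bar\lambda)^*$. It is still parallel there. Fix a point $z_0=(x_0,t_0)$ and write $S_0(\lambda)=S(z_0,\lambda)$. Constants may now depend on $z_0$.

\begin{lemma}\label{cross}
The function $S_0$ extends holomorphically across $\R\setminus\{0\}$, and $|S_0(\xi)|=\sqrt{1+\xi^2}$ there.
\end{lemma}

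\begin{proof}
Let $\xi$ range over a compact subset of $\R\setminus\{0\}$. Fix $\delta\in(0,1)$ and let $\eta\to0^+$. Take $T=\delta/\eta$ in Lemma \ref{far}. Then $\sigma^2\leq C\omega(\delta/\eta)/\delta\to0$. So at some $t\in[T,2T]$,
\[
S(x_0,t,\lambda)=U(x_0,t,\xi)+o(1).
\]

Let $\mathcal T(\lambda)$ be the parallel transport from $(x_0,t)$ to $z_0$ along the vertical segment. The matrix $\mathcal T(\xi)$ is unitary. We have $|V(\lambda)-V(\xi)|\leq C\eta$, and $\eta|t-t_0|\leq3\delta$ for small $\eta$. Gronwall's inequality gives $\mathcal T(\lambda)=\mathcal T(\xi)(I+O(\delta))$. Hence, uniformly in $\xi$,
\[
S_0(\lambda)=\mathcal T(\xi)U(x_0,t,\xi)\mathcal T(\xi)^{-1}+O(\delta)+o(1).
\]
The first term is bounded and skew-Hermitian, and $\delta$ is arbitrary. So $S_0$ is bounded near the compact set, and
\[
S_0(\xi+i\eta)-S_0(\xi-i\eta)=S_0(\lambda)+S_0(\lambda)^*\to0
\]
uniformly. Morera's theorem gives the extension. On the real axis $S_0$ is traceless and skew-Hermitian with determinant $1+\xi^2$, which determines its norm.
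\end{proof}

\begin{lemma}\label{zero}
The singularity of $S_0$ at $\lambda=0$ is removable.
\end{lemma}

\begin{proof}
Fix $\delta>0$. For small $\lambda$ with $\eta>0$ and $\xi\ne0$, take $T=\delta/(|\xi|\eta)\geq\delta/|\lambda|^2$. Then $\sigma^2\leq C\omega(\delta/|\lambda|^2)/\delta$, so Lemma \ref{far} applies if $|\lambda|$ is less than some $\rho(\delta)\le\frac12$. Together with \eqref{trans}, it gives
\[
u(\lambda):=\log^+\frac{|S_0(\lambda)|}{C_1}\leq\frac{C_1\delta}{|\xi|},\qquad 0<|\lambda|<\rho(\delta),
\]
where $C_1$ does not depend on $\delta$. By symmetry and continuity this holds for $\eta\leq0$ as well.

We remove the degeneracy at $\xi=0$ by a standard argument for subharmonic functions (cf.\ \cite{Do}). Let $0<|\lambda_0|<\rho(\delta)/2$, and let $D$ be the disc of centre $\lambda_0$ and radius $|\lambda_0|/2$. Let $\lambda_*$ maximize $\operatorname{dist}(\lambda,\partial D)\,u(\lambda)$ on $\overline D$, and denote the two factors at $\lambda_*$ by $d_*$ and $u_*$. We may assume $d_*u_*>0$.

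On the disc of centre $\lambda_*$ and radius $d_*/2$ we have $u\leq2u_*$. The strip $|\xi|<d_*/12$ covers less than a quarter of this disc. The mean value inequality gives
\[
u_*\leq\frac{u_*}2+\frac{12C_1\delta}{d_*}.
\]
Hence $\frac12|\lambda_0|u(\lambda_0)\leq d_*u_*\leq24C_1\delta$.

Since $\delta$ is arbitrary, $\log^+|S_0(\lambda)|=o(1/|\lambda|)$. The principal part of $S_0$ at $0$ is thus an entire function of $1/\lambda$ of exponential type zero. By Lemma \ref{cross} it is bounded on the real axis. By the Phragm\'en--Lindel\"of theorem it is constant, hence zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
By Lemmas \ref{poles}, \ref{cross} and \ref{zero}, $S_0$ is meromorphic in $\C$, with poles at most at $\pm i$. By \eqref{large} and \eqref{supS}, $|S_0|\leq C|\lambda|$ for $|\eta|\geq\eta_1$.

For $0<\eta\leq\eta_1$ and $|\xi|\geq1$ we have $\kappa\geq\eta/C$. So Lemma \ref{far} applies with $T=C_2/\eta$, if $C_2$ is a large constant. Then \eqref{trans} gives $|S_0|\leq Ce^{C|\lambda|}$ on the two half strips $|\xi|\geq1$, $|\eta|\leq\eta_1$. The function $S_0/\lambda$ is bounded on their boundaries, and hence inside them by the Phragm\'en--Lindel\"of theorem. So $S_0$ is rational and $S_0=O(\lambda)$ at infinity.

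The point $z_0$ was arbitrary. Therefore
\[
Y(z,\lambda)=\lambda Y_1(z)+Y_0(z)+O(\lambda^{-1}).
\]
The coefficients are Cauchy integrals over $|\lambda|=2$, so they are continuous in $z$. Letting $\lambda\to i\infty$ in \eqref{large} and using Fatou's lemma, we get $Y_1=Y_0=0$. Thus \eqref{kill} holds.
\end{proof}

\subsection{Proof of the classification}

Let $S$ be a Killing field of order $n$ of a solution $q$. If $n=0$, then $S=U$ by Liouville's theorem. In that case $\det S=\lambda^2+1$ gives $|q|=1$, and $dS=[A,S]$ shows that $q$ is constant.

For every $n\geq0$, the matrix $M=\lim_{\lambda\to i}(\lambda-i)^nS$ is nonzero, nilpotent and parallel at $i$. Its kernel, which is also its image, is a line $\ell(S)$ spanned by a parallel vector.

\begin{lemma}\label{order}
In the setting of Lemma \ref{back}, $\tilde S=GSG^{-1}$ is a Killing field of $\tilde q$.
\begin{enumerate}
\item If $\psi\notin\ell(S)$, then $\tilde S$ has order $n+1$, and $\ell(\tilde S)$ is spanned by $\psi^\perp$.
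\item If $\psi\in\ell(S)$, then $\tilde S$ has order at most $\max\{n-1,0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{gauge}, from $G(\bar\lambda)^*=G(\lambda)^{-1}$, and from $G=I+O(\lambda^{-1})$. Put $\mu=(\lambda-i)/(\lambda+i)$. In the basis $\psi,\psi^\perp$,
\[
S=\begin{pmatrix}S_{11}&S_{12}\\S_{21}&-S_{11}\end{pmatrix},\qquad
\tilde S=\begin{pmatrix}S_{11}&\mu S_{12}\\ \mu^{-1}S_{21}&-S_{11}\end{pmatrix}.
\]
If $\psi\notin\ell(S)$, then $\psi$ is not an eigenvector of $M$. So $S_{21}$ is exactly of size $\mu^{-n}$ as $\lambda\to i$, and (1) follows.

If $\psi\in\ell(S)$, then $S_{12}$ is exactly of size $\mu^{-n}$, and $S_{11}=O(\mu^{1-n})$. The identity $S_{11}^2+S_{12}S_{21}=-\lambda^2-1$ gives $S_{21}=O(\mu^{2-n})$ when $n\geq1$, and $S_{21}=O(\mu)$ when $n=0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The construction of Section \ref{family} is compatible with the symmetry $(q,\psi)\mapsto(e^{i\theta}q,e^{i\theta\sigma_3/2}\psi)$. We claim that if $q$ has a Killing field $S$ of order $n$, then up to this symmetry $q=q_{n,c}$ and $\ell(S)$ is spanned by $\chi_n$. For $n=0$ this was seen above.

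Let $n\geq1$, and let $\chi$ be a parallel vector spanning $\ell(S)$. By Lemma \ref{order}, $q'=\mathcal B(q,\chi)$ has a Killing field $S'$ of order at most $n-1$. By Lemma \ref{back}, $q=\mathcal B(q',\psi)$ with $\psi=\chi^\perp/|\chi|^2$. The matrices $G$ of these two transformations multiply to a scalar, so the second one takes $S'$ back to $S$. Lemma \ref{order} now shows that $S'$ has order exactly $n-1$ and that $\psi\notin\ell(S')$.

By induction we may assume that $q'=q_{n-1}$ and that $\ell(S')$ is spanned by $\chi_{n-1}$. Then $\psi$ is a multiple of $\psi_n$ for some value of $c_n$. This proves the claim. Together with Proposition \ref{exist}, it gives the representation $q=e^{i\theta}q_{n,c}$.

The converse is contained in Lemma \ref{asym}, which also gives uniqueness. The energy determines $n$, and the limit at infinity then determines $\theta$. For $n\geq1$, the multiples of $\chi_n$ are the only parallel vectors at $i$ which tend to zero. Hence $q_n$ determines $q_{n-1}=\mathcal B(q_n,\chi_n)$ and the line of $\psi_n$. By induction it determines $c_1,\dots,c_{n-1}$, and then $c_n$.
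\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
We may take $q=q_{n,c}$. Equation \eqref{NLS} implies
\[
\partial_t\big(|\partial_xq|^2-(|q|^2-1)^2\big)=2\partial_x\re(\partial_x\bar q\,\partial_tq).
\]
By Lemma \ref{asym}, the integral in $x$ of the density on the left is independent of $t$ and tends to zero as $t\to\infty$. So the two parts of $E(q)=8\pi n(n+1)$ are equal.

Since $|\Pi_{12}|\leq\frac12$, we have $|q|\leq2n+1$, and $(2n+1)^2=1+E(q)/2\pi$. When $c=0$, every $\psi_j(0,0)$ is a multiple of $(1,1)^T$, so $q_{n,0}(0,0)=2n+1$. Finally, $0<E(q)<48\pi$ forces $n=1$.
\end{proof}

\section{Nondegeneracy of the rogue waves}\label{Sec4}

Let $\mathcal K_n$ be the real vector space of smooth solutions of \eqref{lin}, \eqref{class} at $q=q_n$. A dot denotes the first variation in the direction $\phi$. The first two conditions in \eqref{class} say precisely that $\dot W\in L^2$.

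\subsection{Linearized B\"acklund transformation between $q_n$ and $q_{n-1}$}

Let $n\geq1$, $\phi\in\mathcal K_n$, $\chi=\chi_n$ and $\lambda=i$. Equation \eqref{lin} is the compatibility condition of the system
\begin{equation}\label{linlax}
d\dot\chi=A\dot\chi+\dot A\chi ,
\end{equation}
which therefore has smooth solutions on $\R^2$. Let $g=\det(\chi,\dot\chi)$. Adding a parallel vector to $\dot\chi$ changes $g$ by an arbitrary constant. The variation of the projection $\Pi$ onto $\chi$ is
\begin{equation}\label{Pidot}
\dot\Pi=\frac{g\,\chi^\perp\chi^*+\bar g\,\chi(\chi^\perp)^*}{|\chi|^4}.
\end{equation}

The proof of Lemma \ref{back} consists of algebraic identities whose only denominators are powers of $|\psi|$ and of $\lambda\pm i$. It remains valid for $q+\varepsilon\phi$ and $\chi+\varepsilon\dot\chi$, where $\varepsilon$ is a real formal parameter with $\varepsilon^2=0$. Consequently
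\begin{equation}\label{linback}
\phi'=\phi+4\dot\Pi_{12}
\end{equation}
solves \eqref{lin} at $q_{n-1}$, and the corresponding variation of $W_{n-1}$ is $\dot W+2i\partial_x\dot\Pi$.

\begin{proposition}\label{descent}
There is exactly one choice of the constant in $g$ for which $(1+r)^{-3/2}z^{2n}g\in L^2$. With this choice, \eqref{linback} defines a linear map $\mathcal K_n\to\mathcal K_{n-1}$ whose kernel has dimension at most two.
\end{proposition}

\begin{proof}
Let $L^2_w=\{f:(1+r)^{-3/2}f\in L^2\}$ and $h=z^{2n}g$. From \eqref{linlax} we get $dg=\det(\chi,\dot A\chi)$, that is,
\[
(\partial_t-i\partial_x)g=\det(\chi,\dot W\chi),\qquad
\partial_xg=-\bar\phi\,(\chi^1)^2-\phi\,(\chi^2)^2 .
\]
By Lemma \ref{asym}, the first equation gives $\partial_{\bar z}h\in L^2$. The same lemma shows that $z^{2n}\partial_xg=-2\alpha_n^2\re\phi+O(|\phi|/r)$ and $\re\phi=\pm\re(\bar q\phi)+O(|\phi|/r)$. Hence
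\begin{equation}\label{euler}
z\partial_xh-2nh=z^{2n+1}\partial_xg=O\big((1+r)|\re(\bar q\phi)|+|\phi|\big),
\end{equation}
and the right side lies in $L^2_w$.

Using the Fourier transform, choose $h_0$ with $\partial_{\bar z}h_0=\partial_{\bar z}h$ and $\nabla h_0\in L^2$. By Poincar\'e's inequality, the mean square of $h_0$ on dyadic annuli grows at most like a power of $\log r$. So $h_0\in L^2_w$.

The function $H=h-h_0$ is entire. By \eqref{euler}, $zH'-2nH\in L^2_w$, and the only entire functions in $L^2_w$ are the constants. Therefore $H=H_0+H_{2n}z^{2n}$. Subtracting the constant $H_{2n}$ from $g$, we arrive at
\[
h\in L^2_w,\qquad \nabla h\in L^2 .
\]
No other constant gives $h\in L^2_w$. In particular $g$ depends linearly on $\phi$.

For $r\geq1$, formula \eqref{Pidot} reads $\dot\Pi=hB+\bar hB^*$ with $B=z^{-2n}\chi^\perp\chi^*/|\chi|^4$. By Lemma \ref{asym}, $B$ is constant up to $O_*(r^{-1})$. Thus $\dot\Pi\in L^2_w$, and
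\[
\partial_x\dot\Pi=O\big(|\nabla h|+r^{-2}|h|\big)\in L^2 .
\]
This shows that $\phi'\in\mathcal K_{n-1}$.

Suppose $\phi'=0$. By the linearization of Lemma \ref{back}, the variation $\dot\psi$ of $\psi=\chi^\perp/|\chi|^2$ is then parallel for $q_{n-1}$. So $\det(\psi,\dot\psi)$ is a complex constant. By \eqref{Pidot} applied to $\psi$, this constant determines the variation $-\dot\Pi$ of the projection onto $\psi$. It therefore determines $\phi=-4\dot\Pi_{12}$, and the kernel has real dimension at most two.
\end{proof}

\subsection{Proof of the nondegeneracy}

\begin{proof}[Proof of Theorem \ref{nondeg}]
Let $\phi=a+ib\in\mathcal K_0$. Then $a,\partial_xb\in L^2(\R^2)$, and
\[
\partial_tb=\tfrac12\partial_x^2a+2a,\qquad \partial_ta=-\tfrac12\partial_x^2b .
\]
Hence $(\partial_t^2+\frac14\partial_x^4+\partial_x^2)a=0$. The symbol of this operator vanishes only on a set of measure zero, so $a=0$. Then $b$ is independent of $t$, and $\partial_xb\in L^2(\R^2)$ forces it to be constant. Thus $\dim\mathcal K_0=1$. By Proposition \ref{descent},
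\[
\dim\mathcal K_n\leq2n+1 .
\]

The derivative $\phi$ of $e^{i\theta}q_{n,c}$ at $\theta=0$ in a direction $(\dot\theta,\dot c)$ is bounded, and it has $\dot W=O(r^{-2})$ by Lemma \ref{asym}. So it belongs to $\mathcal K_n$. It remains to show that $\phi=0$ implies $(\dot\theta,\dot c)=0$.

The limit at infinity gives $\dot\theta=0$. If $n\geq1$, the variation $\dot\chi_n$ is then parallel and is $O(r^{-n})$. So $\det(\chi_n,\dot\chi_n)$ is a constant which tends to zero at infinity, and $\dot\Pi=0$. By \eqref{linback} the variation of $q_{n-1}$ vanishes, and by induction $\dot c_1=\dots=\dot c_{n-1}=0$. Now $\dot\psi_n=\dot c_n\chi_{n-1}$. Since $\dot\Pi=0$, this vector is proportional to $\psi_n$, whence $\dot c_n=0$.
\end{proof}

\begin{remark}
The exponent two in the energy is used twice: for the compactness of $K_\lambda$, and for the choice of the times in Lemma \ref{far}. Our argument does not classify the solutions for which $W$ only tends to zero, or only belongs to $L^p(\R^2)$ with $p>2$.
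\end{remark}

\end{document}
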